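# Positive Ricci Curvature in Toric Contact Geometry

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that a strict lower bound on the Ricci curvature of an orbifold survives the removal of cyclic branching in codimension two. As a consequence, every compact toric contact manifold of Reeb type has an invariant metric of positive Ricci curvature, which can be taken to be Sasakian-Einstein outside a set of arbitrarily small volume. In dimensions at least five the Reeb condition is also necessary. The same method gives positive Ricci curvature on all smooth projective toric varieties, on the moment-angle manifolds of all simple polytopes, and on all projective manifolds that underlie a Fano orbifold with normal crossing branch divisor.

## 1. Introduction

The aim of this note is to decide which compact toric contact manifolds carry metrics of positive Ricci curvature. We prove in Theorem 5.6 that all those of Reeb type do, in every dimension and with no hypothesis on the first Chern class of the contact structure. The metrics are invariant under the torus and are close to being Einstein. In dimension $2n+1$, given $\epsilon>0$, we can have ${\rm Ric}>2n-\epsilon$ everywhere, with the metric Sasakian-Einstein off a closed set carrying less than a fraction $\epsilon$ of the volume. In dimensions at least five all other toric contact manifolds have infinite fundamental group, so the answer there is complete.

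The argument applies beyond contact geometry. It gives invariant metrics of positive Ricci curvature on every compact symplectic toric manifold and on the moment-angle manifold of every simple polytope (Theorem 5.4). It also applies to many projective manifolds that are neither toric nor Fano (Theorem 4.1).

Boyer and Galicki [BG] showed that toric contact manifolds of Reeb type are reductions of spheres and are Sasakian. Their motivation was the search for positive Einstein metrics. Futaki, Ono and Wang [FOW] later found Sasakian-Einstein metrics when the first Chern class of the contact structure vanishes. For the others, Legendre [Leg] and de Borbon and Legendre [dBL] produced Einstein metrics with orbifold or conical singularities. Smooth metrics of special type are obstructed. A Sasakian metric of positive Ricci curvature requires a positive basic first Chern class [BGN]. A Kähler one requires the manifold to be Fano, and each dimension contains only finitely many toric Fano manifolds.

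Among general Riemannian metrics, the existence results known to us concern low dimensions or special polytopes. Bazaikin and Matvienko constructed invariant metrics of positive Ricci curvature on simply connected $T^2$-manifolds of dimension four [BM1], where Einstein metrics have recently been found as well (see [LS]). They also treated certain moment-angle manifolds [BM2], leaving the general case open. Corro and Galaz-García [CG] obtained positive Ricci curvature, with less symmetry, on the simply connected 5- and 6-manifolds with a torus action of cohomogeneity two.

Our starting point is that any projective toric manifold becomes a Fano orbifold when enough branching is introduced along its toric divisors. This branching cannot in general be removed through Kähler metrics of positive Ricci curvature. We show that it can always be removed through Riemannian ones. Section 2 reviews branching, Section 3 proves the removal theorem, and Sections 4 and 5 give the applications.

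Two tools are borrowed, although we include their proofs. One is the deformation of a metric near a submanifold with fixed 1-jet [Wra, BH], and the other is the lifting of positive Ricci curvature to torus bundles [GPT]. Rounding off a cone with a concave warping function is also a familiar device; compare [SY, BM1]. We do not claim that the resulting metrics can be made Einstein everywhere.

## 2. Divisors and Root Orbifolds

All orbifolds are closed and effective, and objects on them are smooth in uniformizing charts. Throughout, $G$ is a compact Lie group, possibly trivial. We write ${\rm Ric}>\lambda$ when ${\rm Ric}-\lambda g$ is positive definite at every point.

**Definition 2.1:** *A **divisor** on an orbifold $O$ is a complex line orbibundle $L$ with a section $s$ that is transverse to zero in each chart. Divisors $(L_i,s_i)$, $1\le i\le d$, have **normal crossings** if, near each point of a chart, those $s_i$ that vanish at the point form part of a coordinate system in local trivializations. They are **$G$-invariant** if $G$ acts on $O$ and on the $L_i$ preserving the $s_i$.*

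**Definition 2.2:** *Let $(L,s)$ be a divisor and $m$ a positive integer. The **root orbifold** $O_m$ has the same underlying space as $O$. If $U/\Gamma$ is a chart of $O$ on which $L$ is trivialized, with $\Gamma$ acting on the fibre by a character $\chi$, then the corresponding chart of $O_m$ is*
$$\{(x,w)\in U\times{\mathbb C}\ |\ w^m=s(x)\}\ \big/\ \{(\gamma,\zeta)\in\Gamma\times S^1\ |\ \zeta^m=\chi(\gamma)\}.$$

The functions $w$ define a section of a line orbibundle $L^{1/m}$ on $O_m$, and $w^m=s$. The natural map $O_m\to O$ is smooth, and is an isomorphism away from the zero set $D$ of $s$. The construction is $G$-equivariant and commutes with pull-back by submersions.

If $(L,s)$ belongs to a family with normal crossings, the other members pull back to a family with normal crossings on $O_m$. So we can iterate, and obtain an orbifold $O_{\bf m}$ for each ${\bf m}=(m_1,\dots,m_d)$. If $O$ is a complex orbifold and the divisors are holomorphic, then $O_{\bf m}$ is complex. Identifying the real cohomology of the two orbifolds, the Riemann-Hurwitz formula reads
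$$c_1(O_{\bf m})=c_1(O)-\sum_{i=1}^d\Big(1-\frac1{m_i}\Big)c_1(L_i).\tag{2.3}$$

**Proposition 2.4:** *A Kähler class on $O$ is also a Kähler class on $O_{\bf m}$.*

**Proof:** Let $\omega$ be a Kähler form on $O$, and choose Hermitian metrics on the $L_i$. The curvature of $L_i^{1/m_i}$ is pulled back from $O$, so on $O_{\bf m}$ we have
$$i\partial\bar\partial|w_j|^2\ \ge\ i\langle\nabla w_j,\nabla w_j\rangle-C\omega .$$
The pull-back of $\omega$ is semipositive. Its kernel at a point is spanned by directions $\partial/\partial w_j$ with $w_j=0$, and $\sum_j i\langle\nabla w_j,\nabla w_j\rangle$ is positive on that span. Hence $\omega+t\sum_j i\partial\bar\partial|w_j|^2$ is a Kähler form on $O_{\bf m}$ for small $t>0$. ∎

## 3. Removing the Branching

We need two lemmas. The first is known [Wra, BH].

**Lemma 3.1:** *Let $D$ be a closed suborbifold of a Riemannian orbifold $(O,g)$ with ${\rm Ric}>\lambda$, and let $\rho$ be the distance to $D$. Let $g_1$ be a metric near $D$ with ${\rm Ric}>\lambda$ and with the same 1-jet as $g$ along $D$. For every small $\delta>0$ there is a metric $g+\chi(\rho)(g_1-g)$, $0\le\chi\le1$, with ${\rm Ric}>\lambda$, which equals $g_1$ for $\rho\le\delta^2$ and equals $g$ for $\rho\ge\delta$.*

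**Proof:** Put $k=g_1-g$. Then $|k|\le C\rho^2$, $|\nabla k|\le C\rho$ and $|\nabla^2k|\le C$. Take $\chi=\chi_0(\log\rho/\log\delta)$, where $\chi_0=0$ on $(-\infty,1]$ and $\chi_0=1$ on $[2,\infty)$. Since $|\nabla^2\rho|\le C/\rho$, we have
$$|\nabla\chi|\le\frac{C}{\rho|\log\delta|},\qquad|\nabla^2\chi|\le\frac{C}{\rho^2|\log\delta|}.$$
Thus on $\{\rho\le\delta\}$ the tensors $k$ and $\chi k$ are $O(\delta)$ in $C^1$, and $\nabla^2(\chi k)=\chi\nabla^2k+O(1/|\log\delta|)$. The Ricci tensor is an affine function of the second derivatives of the metric, with coefficients depending smoothly on its 1-jet. Therefore
$${\rm Ric}(g+\chi k)=(1-\chi)\,{\rm Ric}(g)+\chi\,{\rm Ric}(g_1)+O(1/|\log\delta|).$$
The claim follows by compactness of $D$. ∎

Next let $(D,g_D)$ be a Riemannian orbifold of dimension $q\ge1$, carrying a Hermitian line orbibundle with a unitary connection. Let $\rho$ be the fibre norm and $\eta$ the connection form on the unit circle bundle. On the complement of the zero section consider the metrics
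$$g_f=d\rho^2+f(\rho)^2\eta^2+b(\rho)^2g_D,\qquad b=1-\Lambda\rho^2.\tag{3.2}$$
The point of the next lemma is that nothing is assumed about the curvature of $D$, and that the constants do not depend on $f$.

**Lemma 3.3:** *Given $m\ge1$ and $\lambda\in{\mathbb R}$, there are $\Lambda,\delta_0>0$ with the following property. If $\delta\le\delta_0$ and $f$ is a smooth function on $[0,\delta]$ with*
$$f(0)=0,\qquad 1\le f'\le m,\qquad f''\le0,$$
*then $g_f$ has ${\rm Ric}>\lambda+1$ on $\{0<\rho\le\delta\}$.*

**Proof:** Let $\Sigma$ be a level set of $\rho$, let $e$ be its unit vertical vector field, and let $X,Y$ be horizontal. The shape operator of $\Sigma$ equals $f'/f$ on $e$ and $b'/b$ on the horizontal space. The Gauss and Riccati equations give
$$\begin{aligned}
{\rm Ric}(\partial_\rho,\partial_\rho)&=-\frac{f''}{f}-q\frac{b''}{b},\\
{\rm Ric}(e,e)&={\rm Ric}^\Sigma(e,e)-\frac{f''}{f}-q\frac{f'b'}{fb},\\
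{\rm Ric}(X,Y)&={\rm Ric}^\Sigma(X,Y)-\Big(\frac{b''}{b}+\frac{f'b'}{fb}+(q-1)\frac{b'^2}{b^2}\Big)g_f(X,Y),\\
{\rm Ric}(e,X)&={\rm Ric}^\Sigma(e,X).
\end{aligned}\tag{3.4}$$
The field $e$ is a unit Killing field of $\Sigma$, so the shape operator is divergence free, and its trace is constant on $\Sigma$. By the Codazzi equation ${\rm Ric}(\partial_\rho,\cdot)$ vanishes on $T\Sigma$.

By O'Neill's formulas [Bes, Chapter 9], ${\rm Ric}^\Sigma$ is the pull-back of the Ricci tensor of $g_D$ up to an error $O(f)$. The hypotheses give $\rho\le f\le m\rho$ and $\rho f'/f\ge1/m$. Also $-b''/b\ge2\Lambda$ and $-b'/b\ge2\Lambda\rho$.

Hence, in an orthonormal frame and up to an error at most $C\rho$, the Ricci tensor of $g_f$ is block diagonal. Its three blocks are bounded below by
$$2q\Lambda,\qquad \frac{2q\Lambda}{m},\qquad 2\Lambda-\sup|{\rm Ric}(g_D)|.$$
Here $C$ depends on $\Lambda$, $m$, $g_D$ and the connection, but not on $f$. Choose $\Lambda>0$ so that these three numbers exceed $\lambda+2$, and then choose $\delta_0$ small. ∎

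We can now remove the branching.

**Theorem 3.5:** *Let $O$ be an orbifold of dimension at least three with a $G$-invariant family of divisors with normal crossings. Suppose that some root orbifold $O_{\bf m}$ has a $G$-invariant metric $g$ with ${\rm Ric}>\lambda$. Then $O$ has a $G$-invariant metric $g'$ with ${\rm Ric}>\lambda$.*

*Moreover, given $\epsilon>0$, one can arrange that $(O,g')$ and $(O_{\bf m},g)$ become isometric after a closed set of volume less than $\epsilon$ is removed from each.*

**Proof:** Since $O_{\bf m}$ is obtained by taking one root at a time, it suffices to treat a single divisor $(L,s)$, with zero set $D$ and $m\ge2$. The remaining divisors are then part of the orbifold structure of $O$. Every choice below is made $G$-invariantly.

*Step 1: coordinates.* Choose a Hermitian metric on $L$ and a tubular retraction $p$ onto $D$. Identify $L$ with $p^*(L|_D)$ near $D$ by unitary parallel transport along the fibres of $p$. By transversality, $(p,s)$ identifies a neighborhood of $D$ in $O$ with a disc bundle in $L|_D$. By Definition 2.2, $(p,w)$ then identifies a neighborhood of $D$ in $O_m$ with a disc bundle in $L^{1/m}|_D$.

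The normal exponential map of $g$ is a second tubular neighborhood of $D$ in $O_m$. We precompose it with the positive bundle automorphism that carries the Hermitian fibre metric to the fibre metric induced by $g$. The two tubular neighborhoods are equivariantly isotopic. Indeed, fibrewise rescaling deforms the transition map between them to this automorphism, and the positive automorphisms form a convex set. Cutting off the generating vector field extends the isotopy, near $D$, to all of $O_m$.

After pulling $g$ back by an equivariant diffeomorphism, we may therefore assume that $(p,w)$ are Fermi coordinates and that $\rho=|w|$ is the distance to $D$.

*Step 2: inserting the model.* In each chart $D$ is the fixed set of the isometry $w\mapsto e^{2\pi i/m}w$, so it is totally geodesic. Let $g_D$ be the induced metric, and let $\eta$ be the connection form of the normal connection on $L^{1/m}|_D$. The expansion of a metric in Fermi coordinates gives
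$$g=d\rho^2+\rho^2\eta^2+g_D+O(\rho^2).$$
Take $\Lambda,\delta_0$ from Lemma 3.3, and let $g_1$ be the metric 3.2 with $f=\rho$. It is smooth near $D$ in $O_m$, has the same 1-jet as $g$ along $D$, and has ${\rm Ric}\ge\lambda+1$ near $D$.

By Lemma 3.1 we may change $g$ inside an arbitrarily thin tube $\{\rho\le\delta\}$, keeping ${\rm Ric}>\lambda$, so that $g=g_1$ on $\{\rho\le2\delta_1\}$. Here $2\delta_1=\delta^2\le\delta_0$.

*Step 3: opening the angle.* Let $\psi$ be a smooth concave function on $[0,\infty)$ which equals $(m-1)t$ near $t=0$ and is constant for $t\ge1$. Let $\chi_1$ be a cutoff function equal to 1 on $[0,\delta_1]$ and to 0 near $2\delta_1$. For $0<\sigma<\delta_1$ put
$$f_\sigma(\rho)=\rho+\sigma\,\psi(\rho/\sigma)\,\chi_1(\rho),$$
and replace $g_1$ by $g_{f_\sigma}$ on $\{0<\rho\le2\delta_1\}$.

On $[0,\delta_1]$ the function $f_\sigma$ satisfies the hypotheses of Lemma 3.3, so ${\rm Ric}>\lambda+1$ there. On $[\delta_1,2\delta_1]$ it converges smoothly to $\rho$ as $\sigma\to0$. So for small $\sigma$ we obtain a metric $\tilde g$ on the complement of $D$ with ${\rm Ric}>\lambda$. Near $D$ it is
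$$\tilde g=d\rho^2+\rho^2(m\eta)^2+(1-\Lambda\rho^2)^2g_D.\tag{3.6}$$

*Step 4: returning to $O$.* The form $m\eta$ is the connection form of the induced connection on $L|_D$. Hence 3.6 is a smooth metric on a disc bundle in $L|_D$, provided $\rho$ is read as the fibre norm of $L$. The actual fibre norm is $r=|s|=\rho^m$, and we correct this by a radial change of variable.

Fix a small $r_0<1$. Choose a smooth function $\kappa$ on $[0,r_0]$ with $\kappa'>0$, equal to $r$ near $0$ and to $r^{1/m}$ near $r_0$. Define $\Psi:O\to O_m$ to be the identity for $r\ge r_0$. For $r\le r_0$, let it preserve $p$ and $s/|s|$ and send $|s|=r$ to $|w|=\kappa(r)$.

Then $\Psi$ is an equivariant diffeomorphism off $D$. By 3.6, the metric $g'=\Psi^*\tilde g$ extends smoothly over $D$ in $O$. By continuity it has ${\rm Ric}\ge\lambda+1$ along $D$, so ${\rm Ric}>\lambda$ everywhere.

Up to diffeomorphism, the metric has been changed only in the tube $\{\rho\le\delta\}$. Since $f_\sigma\le m\rho$, this tube has volume $O(\delta^2)$ both before and after the change. This proves the last assertion. ∎

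## 4. Fano Orbifolds and Torus Bundles

The first application involves no symmetry.

**Theorem 4.1:** *Let $X$ be a compact complex manifold or orbifold of complex dimension at least two, with holomorphic divisors $(L_i,s_i)$ having normal crossings. Suppose that*
$$c_1(X)-\sum_i\Big(1-\frac1{m_i}\Big)c_1(L_i)$$
*is a Kähler class for some positive integers $m_i$. Then $X$ has a Riemannian metric of positive Ricci curvature. It can be chosen invariant under any compact group of holomorphic automorphisms that preserves each divisor.*

**Proof:** By 2.3 and Proposition 2.4, $c_1(X_{\bf m})$ is a Kähler class on $X_{\bf m}$. Choose an invariant Kähler form $\omega$ in $2\pi c_1(X_{\bf m})$. Yau's theorem [Yau], which holds for orbifolds [Fau], gives a unique Kähler form in this class whose Ricci form is $\omega$. By uniqueness it is invariant. Now apply Theorem 3.5 with $\lambda=0$. ∎

**Corollary 4.2:** *Let $X$ be a smooth projective variety of dimension at least two, and $D=\sum D_i$ a simple normal crossing divisor. Suppose that $-K_X-D$ is nef and that some divisor $\sum n_iD_i$ with positive integer coefficients is ample. Then $X$ has a metric of positive Ricci curvature. So does every variety obtained from $X$ by successively blowing up strata of the boundary.*

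**Proof:** Let $N$ be a common multiple of the $n_i$, and put $m_i=N/n_i$. The class in Theorem 4.1 is then $(-K_X-D)+N^{-1}\sum n_iD_i$, which is ample.

If a stratum is blown up and the exceptional divisor $E$ is added to the boundary, then $K_X+D$ is pulled back. A large multiple of the pull-back of $\sum n_iD_i$, minus $E$, is ample and has positive coefficients. So the hypotheses persist. ∎

**Example 4.3:** Bott-Samelson varieties satisfy the hypotheses of Corollary 4.2 with their standard boundary [BK, Chapter 2].

For an example with odd cohomology, let $X$ be the blow-up of ${\mathbb{CP}}^3$ along a smooth plane curve of degree $e$. Let $H$ be the hyperplane class and $E$ the exceptional divisor. We branch to order $m$ along the strict transform of the plane, whose class is $H-E$. The class in Theorem 4.1 becomes $m^{-1}\big((3m+1)H-E\big)$, and this is ample once $3m+1>e$. So $X$ has positive Ricci curvature for every $e$, while $b_3(X)=(e-1)(e-2)$.

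To pass to torus bundles we use the following orbifold form of a theorem of Gilkey, Park and Tuschmann [GPT].

**Proposition 4.4:** *Let $Y\to B$ be a principal orbibundle whose structure group is a torus $A$, with $b_1(Y)=0$. Let $G$ act on $Y$, commuting with $A$. If $B$ has a $G$-invariant metric $g_B$ of positive Ricci curvature, then $Y$ has a $G\times A$-invariant one.*

**Proof:** By Hodge theory there is a $G$-invariant connection $(\theta^a)$ whose curvature forms $F^a$ are harmonic. The $F^a$ are linearly independent. Otherwise some combination of the $\theta^a$ would be a closed 1-form with a nonzero period on a fibre.

Hence the matrix function $Q^{ab}=\frac14\sum_{i,j}F^a_{ij}F^b_{ij}$ has a positive definite mean value $\bar Q$. Let $S$ be the symmetric matrix function of mean zero with $\frac12\,{\rm div}\nabla S=Q-\bar Q$. It is $G$-invariant. Consider the metrics
$$g_t=g_B+\sum_{a,b}h_{ab}\,\theta^a\theta^b,\qquad h=t^2(I+t^2S).$$
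Put $v=\sqrt{\det h}$. The vertical, mixed and horizontal parts of the Ricci tensor of such a metric are, respectively,
$$\begin{gathered}
hQh-\frac1{2v}\,h\,{\rm div}(v\,h^{-1}\nabla h),\qquad \pm\frac1{2v}\,{\rm div}\Big(v\sum_b h_{ab}F^b\Big),\\
{\rm Ric}(g_B)-\nabla^2\log v-\tfrac14\,{\rm tr}(h^{-1}dh\otimes h^{-1}dh)-\tfrac12\sum_{a,b,k}h_{ab}F^a_{\cdot k}F^b_{\cdot k}.
\end{gathered}$$
Since ${\rm div}F^a=0$, in an orthonormal frame these three parts are
$$t^2\bar Q+O(t^4),\qquad O(t^3),\qquad {\rm Ric}(g_B)+O(t^2).$$
So $g_t$ has positive Ricci curvature for small $t$. ∎

In particular, a quasi-regular Sasakian manifold has a metric of positive Ricci curvature whenever its space of leaves satisfies the hypothesis of Theorem 4.1. Its basic first Chern class need not be positive.

## 5. Positive Ricci Curvature on Toric Contact Manifolds of Reeb Type

We first recall the description of compact symplectic toric orbifolds due to Lerman and Tolman [LT]. Such an orbifold $(B^{2n},\omega)$ corresponds to a simple polytope
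$$P=\{x\in{\mathbb R}^n\ |\ \ell_i(x)=\langle x,v_i\rangle+a_i\ge0,\ 1\le i\le d\},$$
with one inequality for each facet. Here $v_i$ is the primitive inward normal multiplied by the label of the facet. The *moment-angle manifold* of $P$ is
$$Z_P=\{z\in{\mathbb C}^d\ |\ |z_i|^2=\ell_i(x)\ \text{for all } i,\ \text{for some } x\in P\}.$$
It is defined for any simple polytope, rational or not, and is 2-connected [BP].

One has $B=Z_P/K$, where $K$ is the kernel of the map $T^d\to T^n$ given by $e_i\mapsto v_i$. As a complex orbifold, $B$ is the quotient of an open subset of ${\mathbb C}^d$ by $K_{\mathbb C}$. The coordinates $z_i$ define $T^n$-invariant holomorphic divisors $(L_i,s_i)$ with normal crossings, and
$$c_1(B)=\sum_ic_1(L_i),\qquad[\omega]=c\sum_ia_i\,c_1(L_i)\tag{5.1}$$
for a normalizing constant $c>0$. The substitution $z_i=w_i^{m_i}$ identifies $B_{\bf m}$ with the toric orbifold whose normals are $m_iv_i$.

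We use the orbifold version of the theorem of Wang and Zhu.

**Theorem 5.2** [WZ, Leg]**:** *If all the $a_i$ are equal and the barycenter of $P$ is the origin, then $B$ has a $T^n$-invariant Kähler-Einstein metric of positive scalar curvature.*

The following consequence is also contained in [Leg].

**Proposition 5.3:** *If $P$ has rational vertices, then some root orbifold $B_{\bf m}$ has a $T^n$-invariant Kähler-Einstein metric of positive scalar curvature whose Kähler class is a positive multiple of $[\omega]$.*

**Proof:** The barycenter of $P$ is rational. After translating it to the origin, the $a_i$ are positive rational numbers. Choose $N>0$ so that all $m_i=N/a_i$ are integers. Then
$$P=\{x\ |\ \langle x,m_iv_i\rangle+N\ge0\ \text{for all } i\},$$
so Theorem 5.2 applies to $B_{\bf m}$. By 2.3 and 5.1, $c_1(B_{\bf m})=N^{-1}\sum_ia_ic_1(L_i)$, which is a positive multiple of $[\omega]$. ∎

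**Theorem 5.4:** *The following spaces have torus-invariant metrics of positive Ricci curvature:*

*(i) every compact symplectic toric manifold, and so every smooth projective toric variety;*

*(ii) the moment-angle manifold $Z_P$ of every simple polytope $P$ of positive dimension.*

**Proof:** For $n=1$ these are $S^2$ and $S^3$, so let $n\ge2$. Let $B$ be any compact symplectic toric orbifold. A small change of the $a_i$ makes the vertices of $P$ rational without changing the complex toric orbifold $B$. By Proposition 5.3 and Theorem 3.5, $B$ has an invariant metric of positive Ricci curvature. This includes (i).

For (ii), note that $Z_P$ is a transverse intersection of $T^d$-invariant real quadrics. A small change of the $\ell_i$ therefore does not change its equivariant diffeomorphism type, and we may assume that the $v_i$ are rational. Use the lattice that they generate, so that $K$ is connected. Then $Z_P\to B$ is a principal torus orbibundle with simply connected total space. Proposition 4.4 applies with $G=T^d$. ∎

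Moment-angle manifolds can have arbitrary torsion in homology [BoM] and nontrivial Massey products of arbitrarily high order [Lim]. So both phenomena occur among 2-connected manifolds of positive Ricci curvature.

For quasitoric manifolds that are not symplectic toric we obtain only a stable statement.

**Corollary 5.5:** *If $M$ is a quasitoric manifold, then $M\times S^q$ has a metric of positive Ricci curvature for every $q\ge\max(2,b_2(M))$.*

**Proof:** The manifold $M$ is the quotient of some $Z_P$ by a freely acting subtorus of $T^d$ of dimension $b_2(M)$ [BP]. Give $Z_P$ the metric of Theorem 5.4. By Lott's theorem on Riemannian submersions [Lot, Theorem 2], the quotient metric, weighted by the fibre volume $\phi$, has positive $q$-Bakry-Émery Ricci tensor. This tensor is the horizontal Ricci tensor of the warped product $g_M+t^2\phi^{2/q}g_{S^q}$. The mixed part of that Ricci tensor vanishes, and its vertical part is positive for small $t$. ∎

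We come to the main result. Recall that a toric contact manifold is of *Reeb type* if the Lie algebra of its torus contains the Reeb vector field of an invariant contact form.

**Theorem 5.6:** *Let $M$ be a compact toric contact manifold of Reeb type, of dimension $2n+1\ge3$, with torus $T$. For every $\epsilon>0$ there is a smooth $T$-invariant Riemannian metric on $M$ such that*
$${\rm Ric}>2n-\epsilon$$
*everywhere, and which is Sasakian-Einstein outside a closed set carrying less than a fraction $\epsilon$ of the total volume. In particular, $M$ has a $T$-invariant metric of positive Ricci curvature.*

**Proof:** By [BG, Proposition 4.17] there is an invariant contact form whose Reeb vector field generates a circle in $T$. The quotient by this circle is a compact symplectic toric orbifold $(B,\omega)$. The map $M\to B$ is a principal circle orbibundle whose Euler class is a nonzero multiple of $[\omega]$. Since the Euler class is rational, we may rescale $\omega$ and translate the polytope so that its vertices are rational.

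Choose ${\bf m}$ by Proposition 5.3. Let $(g_{KE},\omega_{KE})$ be the resulting Kähler-Einstein structure on $B_{\bf m}$, normalized by ${\rm Ric}=2n+2$.

The toric divisors of $B$ pull back to $T$-invariant divisors on $M$ with normal crossings. The root orbifold $M_{\bf m}$ is the pull-back of $M\to B$ to $B_{\bf m}$, so its Euler class is a nonzero multiple of $[\omega_{KE}]$. Hence a constant multiple $\theta$ of a suitable $T$-invariant connection form satisfies $d\theta=2\omega_{KE}$. Then
$$g=g_{KE}+\theta^2$$
is a $T$-invariant Sasakian-Einstein metric on the orbifold $M_{\bf m}$, with ${\rm Ric}=2n$.

Apply Theorem 3.5 with $O=M$, $G=T$ and $\lambda=2n-\epsilon$. It gives a smooth invariant metric on $M$ with ${\rm Ric}>2n-\epsilon$. This metric is isometric to $g$ after closed sets of arbitrarily small volume are removed from both spaces. Since the volume of $(M_{\bf m},g)$ is fixed, the set removed from $M$ can be made an arbitrarily small fraction of the whole. ∎

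Combining this with Lerman's classification, we obtain:

**Theorem 5.7:** *For a compact connected toric contact manifold $M$ of dimension at least five, the following are equivalent:*

*(i) $M$ is of Reeb type;*

*(ii) $M$ has a torus-invariant metric of positive Ricci curvature;*

*(iii) $\pi_1(M)$ is finite.*

**Proof:** Theorem 5.6 shows that (i) implies (ii), and Myers' theorem that (ii) implies (iii). Let $\dim M=2n+1$. By [Ler, Theorem 2.18], if $M$ is not of Reeb type, then it is either a principal $T^{n+1}$-bundle over $S^n$ or a product $T^k\times S^{2n+1-k}$ with $k\ge1$. In both cases $\pi_1(M)$ is infinite. ∎

## Bibliography

[BH] C. Bär and B. Hanke, *Local flexibility for open partial differential relations*, Comm. Pure Appl. Math. 75 (2022), 1377-1415.

[BM1] Ya. V. Bazaikin and I. V. Matvienko, *On four-dimensional $T^2$-manifolds of positive Ricci curvature*, Siberian Math. J. 48 (2007), 778-783.

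[BM2] Ya. V. Bazaikin and I. V. Matvienko, *On the moment-angle manifolds of positive Ricci curvature*, Siberian Math. J. 52 (2011), 11-22.

[Bes] A. L. Besse, *Einstein Manifolds*, Springer-Verlag, Berlin, 1987.

[dBL] M. de Borbon and E. Legendre, *Toric Sasaki-Einstein metrics with conical singularities*, Selecta Math. 28 (2022).

[BoM] F. Bosio and L. Meersseman, *Real quadrics in ${\mathbb C}^n$, complex manifolds and convex polytopes*, Acta Math. 197 (2006), 53-127.

[BG] C. P. Boyer and K. Galicki, *A note on toric contact geometry*, J. Geom. Phys. 35 (2000), 288-298.

[BGN] C. P. Boyer, K. Galicki, and M. Nakamaye, *On positive Sasakian geometry*, Geom. Dedicata 101 (2003), 93-102.

[BK] M. Brion and S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, Boston, 2005.

[BP] V. M. Buchstaber and T. E. Panov, *Toric Topology*, Amer. Math. Soc., Providence, 2015.

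[CG] D. Corro and F. Galaz-García, *Positive Ricci curvature on simply-connected manifolds with cohomogeneity-two torus actions*, Proc. Amer. Math. Soc. 148 (2020), 3087-3097.

[Fau] M. Faulk, *On Yau's theorem for effective orbifolds*, Expo. Math. 37 (2019), 382-409.

[FOW] A. Futaki, H. Ono, and G. Wang, *Transverse Kähler geometry of Sasaki manifolds and toric Sasaki-Einstein manifolds*, J. Differential Geom. 83 (2009), 585-635.

[GPT] P. B. Gilkey, J. Park, and W. Tuschmann, *Invariant metrics of positive Ricci curvature on principal bundles*, Math. Z. 227 (1998), 455-463.

[Leg] E. Legendre, *Toric Kähler-Einstein metrics and convex compact polytopes*, J. Geom. Anal. 26 (2016), 399-428.

[Ler] E. Lerman, *Contact toric manifolds*, J. Symplectic Geom. 1 (2003), 785-828.

[LT] E. Lerman and S. Tolman, *Hamiltonian torus actions on symplectic orbifolds and toric varieties*, Trans. Amer. Math. Soc. 349 (1997), 4201-4230.

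[LS] M. Li and S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425.

[Lim] I. Yu. Limonchenko, *On higher Massey products and rational formality for moment-angle manifolds over multiwedges*, Proc. Steklov Inst. Math. 305 (2019), 161-181.

[Lot] J. Lott, *Some geometric properties of the Bakry-Émery-Ricci tensor*, Comment. Math. Helv. 78 (2003), 865-883.

[SY] J.-P. Sha and D.-G. Yang, *Positive Ricci curvature on the connected sums of $S^n\times S^m$*, J. Differential Geom. 33 (1991), 127-137.

[WZ] X.-J. Wang and X. Zhu, *Kähler-Ricci solitons on toric manifolds with positive first Chern class*, Adv. Math. 188 (2004), 87-103.

[Wra] D. J. Wraith, *Deforming Ricci positive metrics*, Tokyo J. Math. 25 (2002), 181-189.

[Yau] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge-Ampère equation I*, Comm. Pure Appl. Math. 31 (1978), 339-411.
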